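# Optimal quantitative stability for the sharp Sobolev inequality under nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a complete $n$-manifold with nonnegative Ricci curvature and Euclidean volume growth. We add a remainder term to the sharp $L^p$-Sobolev inequality on $M$. For every $1<p<n$, the deficit controls the $n$-th power of the gradient distance to the Talenti bubbles. For $p=1$, the isoperimetric deficit controls the $n$-th power of the asymmetry. The constants depend only on $n$ and $p$, and the exponent $n$ is optimal.

## 1. Introduction

Throughout, $(M,g)$ is a complete connected noncompact manifold of dimension $n\ge2$ with
$$\mathrm{Ric}\ge0,\qquad \theta:=\lim_{s\to\infty}\frac{\mathrm{vol}\,B(x,s)}{\omega_ns^n}>0 .$$
Write $d_z=d(z,\cdot)$, $p^*=np/(n-p)$ and $p'=p/(p-1)$. Let $\dot W^{1,p}(M)$ be the completion of $C_c^\infty(M)$ in the norm $\|\nabla f\|_p$. For $1\le p<n$ the sharp Sobolev inequality is
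$$\|f\|_{p^*}\le \mathsf{AT}(n,p)\,\theta^{-1/n}\|\nabla f\|_p,\tag{1.1}$$
where $\mathsf{AT}(n,p)$ is the Aubin–Talenti constant. For $p>1$, a *bubble* is a function $aU(b\,d_z)$ with $a\in\mathbb R$, $b>0$, $z\in M$ and
$$U(s)=(1+s^{p'})^{-(n-p)/p}.$$

### Previous results

Inequality (1.1) is due to Brendle [B] for $p=1$, following work of Agostiniani, Fogagnolo and Mazzieri in dimension three, and to Balogh and Kristály [BK] for $p>1$. It is the main theorem of Kristály [K], who proves it by optimal transport. For equality cases see [B, CM, NV2].

To my knowledge, the strongest refinement of (1.1) is the *qualitative* stability theorem of Nobili and Violo, proved in [NV1] for $p=2$ and in [NV3] for $1<p<n$; see also the survey [N]. It says that almost extremal functions are close to bubbles in gradient norm. The proof is by compactness and gives no rate.

Rates are known in other settings.

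- In $\mathbb R^n$ the optimal stability exponent is $\max\{2,p\}$, by Bianchi–Egnell [BE], Fusco–Maggi–Pratelli [FMP] and Figalli–Zhang [FZ].
- Under $\mathrm{Ric}\ge n-1$, Cavalletti, Maggi and Mondino [CMM] proved a quantitative Lévy–Gromov inequality.
- Also under $\mathrm{Ric}\ge n-1$, Fathi and Violo [FV] recently obtained a rate for the distribution of values of an almost extremal function when $p=2$.

### New results

Define the deficit
$$\delta_p(f)=\mathsf{AT}(n,p)\,\theta^{-1/n}\frac{\|\nabla f\|_p}{\|f\|_{p^*}}-1 .$$
Inequality (1.1) says that $\delta_p(f)\ge0$.

**Theorem 1.** *Let $1<p<n$. There is $c(n,p)>0$ such that every nonzero $f\in\dot W^{1,p}(M)$ satisfies*
$$\delta_p(f)\ \ge\ c(n,p)\,\inf_{a,b,z}\left(\frac{\|\nabla(f-aU(b\,d_z))\|_p}{\|\nabla f\|_p}\right)^{n}.$$

**Theorem 2.** *There is $c(n)>0$ such that every set $E\subset M$ of finite perimeter with $\mathrm{vol}(E)=\theta\omega_nR^n\in(0,\infty)$ satisfies*
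$$\frac{\mathrm{Per}(E)}{n\theta\omega_nR^{n-1}}-1\ \ge\ c(n)\,\inf_{z}\left(\frac{\mathrm{vol}(E\,\triangle\,B(z,R))}{\mathrm{vol}(E)}\right)^n .$$

**Theorem 3.** *For every $n\ge2$ and $\theta\in(0,1)$ there is a smooth $M$ with nonnegative sectional curvature and asymptotic volume ratio $\theta$ on which Theorem 1 (for each $p$) and Theorem 2 fail with any exponent smaller than $n$. This holds even if the constant is allowed to depend on $M$.*

The constants in Theorems 1 and 2 do not depend on $M$, not even through $\theta$. Theorem 3 shows that the Euclidean exponent $\max\{2,p\}$ is false in this class when $n\ge3$.

### Method

We replace an almost isoperimetric set by a set of almost constant mean curvature, using a penalization in the spirit of Cicalese and Leonardi [CL]. The Heintze–Karcher comparison, used as in Gromov's proof of the Lévy–Gromov inequality, shows that the distance from the new boundary is almost the radial function of a cone (§3). In §4 we compare it with the distance from a point, sharpening the Poisson equation and Bochner argument of Cheeger and Colding [CC]. In §5 a calibration argument controls functions of almost minimal energy on one annulus; for related Euclidean arguments see [FJ, HL]. In §6 we sum over dyadic annuli.

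## 2. Conventions and tools

We use the normalized measure $\mathfrak m=\mathrm{vol}/(\theta\omega_n)$ and perimeter $P=\mathrm{Per}/(\theta\omega_n)$. Integrals and norms on $M$ refer to $\mathfrak m$. With this normalization, (1.1) has the same constant as on $(\mathbb R^n,dx/\omega_n)$. The hypotheses and theorems are invariant under scaling of $g$.

Constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $n$ and $p$; in §3 they depend only on $n$. The number $\delta>0$ is always small in terms of these parameters. We put
$$\varepsilon=\delta^{1/n},\qquad q=\max\{2,p\},\qquad\text{so that }\ \sqrt\delta\le\delta^{1/q}\le\varepsilon .$$

We use the following known results.

**(T1) Comparison geometry.** The ratio $\mathfrak m(B(x,s))/s^n$ is nonincreasing, hence at least $1$. The volume density in polar coordinates, divided by $s^{n-1}$, is nonincreasing along each radial geodesic. Also $\Delta(d_z^2/2)\le n$ weakly.

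**(T2) Isoperimetry** [B]. Sets of finite volume satisfy $\mathcal D(E):=P(E)-n\,\mathfrak m(E)^{1-1/n}\ge0$. Consequently, for compactly supported $w\in W^{1,1}$,
$$\|w\|_1\le\mathfrak m(w\ne0)^{1/n}\|\nabla w\|_1 .\tag{2.1}$$

**(T3) Regularity** ([Ma, Part III]; see [Mo] for the Riemannian setting). Suppose $P(F)\le P(F')+C\mathfrak m(F\triangle F')$ for all $F'$. Then $F$ has an open representative whose boundary is the disjoint union of a $C^{1,\alpha}$ hypersurface $\Sigma$ and a closed $\mathcal H^{n-1}$-null set. A boundary point touched by a ball from either side lies in $\Sigma$, because a minimizing cone contained in a half-space is flat.

**(T4) Cheng–Yau estimate** [CY]. Under $\mathrm{Ric}\ge0$, a positive harmonic function $\phi$ on $B(x,2s)$ satisfies $|\nabla\log\phi|\le C/s$ on $B(x,s)$.

**(T5) Euclidean stability** [FZ]. Theorem 1 holds for $M=\mathbb R^n$ with exponent $q$ in place of $n$.

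Put $N(t)=\min\{t^2,|t|\}$, and $G(t)=t^p-1-p(t-1)$ for $t\ge0$. The following inequalities are elementary:
$$G(t)\ge cN(t-1),\qquad |t-1|^p\le C\big(G(t)+G(t)^{p/q}\big),\tag{2.2}$$
$$N(s+t)\le4N(s)+4N(t),\qquad |st|\le\tfrac14s^2+C_LN(t)\quad\text{if }|s|\le L.\tag{2.3}$$
For unit vectors $e,e'$ and numbers $a,b\ge0$ we also have
$$\max\{a,b\}\,|e-e'|\le2|ae-be'|.\tag{2.4}$$

## 3. An almost conical radial function

In §§3–4, $E$ is a set with $1\le\mathfrak m(E)\le2^n$ and $\mathcal D(E)\le\delta$.

**Lemma 3.1.** *There is a bounded set $F$ as in (T3) with*
$$\mathcal D(F)\le3\delta,\qquad \mathfrak m(E\triangle F)\le3\sqrt\delta .$$
*Its regular boundary $\Sigma$ is smooth. With $R=\mathfrak m(F)^{1/n}$, the mean curvature of $\Sigma$ satisfies $|H-(n-1)/R|\le\sqrt\delta$.*

*Proof.* Choose a smooth $\psi:M\to[-1,1]$, equal to $1$ outside a compact set, with $\|\psi-(1-2\cdot\mathbf 1_E)\|_1\le\sqrt\delta$. For sets of finite volume put
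$$\mathcal J(F)=\mathcal D(F)+\sqrt\delta\int_F\psi .$$
Since $\int_F(1-2\cdot\mathbf 1_E)=\mathfrak m(E\triangle F)-\mathfrak m(E)$, the inequality $\mathcal J(F)\le\mathcal J(E)$ implies
$$\mathcal D(F)+\sqrt\delta\,\mathfrak m(E\triangle F)\le3\delta.\tag{3.1}$$

By (T2), a minimizing sequence $F_j$ therefore has bounded volume and perimeter. Along a subsequence, $F_j\to F$ in $L^1_{\rm loc}$ and $\mathfrak m(F_j)\to\mathfrak m(F)+m$ for some $m\ge0$.

By the coarea formula we can cut $F_j$ along spheres whose radii tend slowly to infinity, with the area of the cut tending to zero. The inner pieces converge to $F$ in $L^1$. Applying (T2) to the outer pieces gives $\liminf P(F_j)\ge P(F)+nm^{1-1/n}$. Also $\int_{F_j}\psi\to\int_F\psi+m$. Since $t^{1-1/n}$ is subadditive, $F$ minimizes $\mathcal J$, and it satisfies (3.1).

As $\mathfrak m(F)\ge1/2$, minimality gives the hypothesis of (T3). The first variation gives $H=(n-1)/R-\sqrt\delta\,\psi$, so $\Sigma$ is smooth.

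Finally, put $m(t)=\mathfrak m(F\setminus B(x,t))$. Comparison with $F\cap B(x,t)$ and (T2) give $n\,m(t)^{1-1/n}\le-2m'(t)+Cm(t)$ for a.e. $t$. Since $m(t)\to0$, it vanishes for large $t$. ∎

### Normal coordinates

Let $r$ be $R$ plus the signed distance from $\partial F$, so that $F=\{r<R\}$. The function $r$ is proper and $1$-Lipschitz. For $y\in\Sigma$ let $\gamma_y$ be the unit speed outward normal geodesic with $\gamma_y(R)=y$. Let $I_y\ni R$ be the maximal open interval on which $r(\gamma_y(s))=s$. We call $\gamma_y(I_y)$ a *ray*. Nearest points of $\partial F$ lie in $\Sigma$ by (T3), so the rays partition $M$ up to a null set.

Put
$$h(y)=\frac{n-1}{H(y)}-R=O(\sqrt\delta),\qquad \tau=s+h(y).$$
We also regard $h$ and $\tau=r+h$ as functions defined a.e. on $M$, and write $\partial_rw=\nabla r\cdot\nabla w$.

Let $J_y$ be the Jacobian of the normal exponential map. Since $\mathrm{Ric}\ge0$, the function $J_y^{1/(n-1)}$ is concave on $I_y$. Its tangent line at $s=R$ is $\tau/(R+h)$. Hence $I_y\subset(-h,\infty)$ and
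$$J_y(s)=\sigma_y(s)\Big(\frac{\tau}{R+h}\Big)^{n-1},$$
where $\sigma_y(R)=1$, and $\sigma_y$ is nondecreasing for $s<R$ and nonincreasing for $s>R$. Extend $\sigma_y$ by zero outside $I_y$. With the measure $d\mu=dP/(n(R+h)^{n-1})$ on $\Sigma$, we have $\mu(\Sigma)\le C$ and
$$\int\phi\,d\mathfrak m=\int_\Sigma\int_{I_y}\phi(\gamma_y(s))\,n\tau^{n-1}\sigma_y(s)\,ds\,d\mu(y).\tag{3.2}$$

The basic estimate is that the total loss of volume along the rays is of order $\delta$.

**Lemma 3.2.** *The three quantities*
$$D_+=\int_\Sigma(1-\sigma_y(\infty))\,d\mu,\qquad D_-=\int_\Sigma\int_{-h}^R(1-\sigma_y)\,n\tau^{n-1}ds\,d\mu,\qquad \bar h=\int_\Sigma h\,d\mu$$
*are $O(\delta)$.*

*Proof.* Since $F$ is bounded, $\mathfrak m(r<s)/s^n\to1$ as $s\to\infty$. By (3.2) this means $\int\sigma_y(\infty)\,d\mu=1$, so $\mu(\Sigma)=1+D_+$. The volume and perimeter of $F$ give
$$R^n=\int(R+h)^nd\mu-D_-,\qquad n\int(R+h)^{n-1}d\mu\le nR^{n-1}+3\delta .$$
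Expanding and using $h^2\le C\delta$, we get
$$D_-=R^nD_++nR^{n-1}\bar h+O(\delta),\qquad RD_++(n-1)\bar h\le C\delta .$$
Eliminating $\bar h$ gives $RD_++(n-1)R^{1-n}D_-\le C\delta$. Since $D_\pm\ge0$, all three bounds follow. ∎

We record three consequences.

**Distribution of $r$.** We have $(s+h)_+^n=s^n+ns^{n-1}h+O(\delta)$ for $0\le s\le20$. Hence
$$\mathfrak m(r<s)=s^n+O(\delta)\qquad(0\le s\le20).\tag{3.3}$$

**Most rays are long.** Call $y$ *good* if $\sigma_y\ge\frac12$ on $[\frac12,\infty)$. Lemma 3.2 and the monotonicity of $\sigma_y$ give
$$\mu(y\text{ not good})\le C\delta,\qquad \mu\{y:s\notin I_y\}\le C\delta s^{-n}\quad(0<s\le20).\tag{3.4}$$
For $s\le C\sqrt\delta$ the second bound is trivial.

**Integration by parts.** Let $w$ be bounded, Lipschitz on each ray, and zero on $\{r\ge20\}$. Then
$$\Big|\int(\tau\,\partial_rw+nw)\Big|\le C\delta\sup|w|.\tag{3.5}$$
Indeed, the integral along one ray is $n\int(\tau^nw)'\sigma_y\,ds=-n\int\tau^nw\,d\sigma_y$, and
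$$\int_{-h}^{20}\tau^n|d\sigma_y|\le\int_{-h}^R(1-\sigma_y)\,n\tau^{n-1}ds+C(1-\sigma_y(\infty)).$$
By approximation, (3.5) also holds for bounded $w\in W_0^{1,2}(\{r<20\})$.

For a fixed Lipschitz function $\phi$ supported in $[1,19]$, put $\mathcal L\phi=\phi'+(n-1)\phi/s$. Let $w$ be bounded and locally Lipschitz on $\{r<20\}$. Applying (3.5) to $w\phi(r)/\tau$ gives
$$\Big|\int\big(\phi(r)\,\partial_rw+w\,\mathcal L\phi(r)\big)\Big|\le C_\phi\big(\sqrt\delta\,\|w\|_1+\delta\sup|w|\big).\tag{3.6}$$

### The centre

Let $o$ be a minimum point of $r$. By (3.3) and $I_y\subset(-h,\infty)$, we have $|r(o)|\le C\varepsilon$.

**Lemma 3.3.** *On $\{r\le20\}$ we have $|r-d_o|\le C\varepsilon$.*

*Proof.* The bound $r\le d_o+C\varepsilon$ holds on all of $M$, because $r$ is $1$-Lipschitz.

For the converse, let $s=r(x)\in[K\varepsilon,20]$ and $\ell=K'(\delta/s)^{1/(n-1)}$. We choose $K'$ large, and then $K\ge1$ so large that $\ell\le s/2$. By (3.2) and (3.4), the rays with $s/2\notin I_y$ fill a part of $B(x,\ell)$ of measure at most
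$$C\delta s^{-n}\cdot s^{n-1}\ell<\ell^n\le\mathfrak m(B(x,\ell)).$$
So some ray with $s/2\in I_y$ meets $B(x,\ell)$. This gives a point $x'$ with $r(x')=s/2$ and $d(x,x')\le s/2+2\ell$.

Iterate until $r<K\varepsilon$. The errors $2\ell$ form a geometric sequence with sum at most $C(\delta/\varepsilon)^{1/(n-1)}=C\varepsilon$. Thus $x$ lies within distance $r(x)+C\varepsilon$ of $\{r\le K\varepsilon\}$.

It remains to bound the diameter of this set. If it contained two points at distance at least $2L\varepsilon$, then $\{r<(K+L)\varepsilon\}$ would contain two disjoint balls of radius $L\varepsilon$. By (T1) and (3.3), we would have $2L^n\le(K+L)^n+C$. This is false for a large constant $L$. ∎

**Proof of Theorem 2.** Scale so that $\mathfrak m(E)=1$. Suppose $\mathcal D(E)\le\delta$ with $\delta$ small. Both $F$ and $B(o,1)$ contain $\{r<1-C\varepsilon\}$ and are contained in $\{r<1+C\varepsilon\}$. So (3.3) and Lemma 3.1 give $\mathfrak m(E\triangle B(o,1))\le C\delta^{1/n}$.

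For the remaining case, where $\mathcal D(E)\ge c$, it suffices to find $z$ with $\mathfrak m(B(z,1))\le C\,P(E)^{1/n}$, or else to know that the asymmetry is bounded. In general only the bound $\mathfrak m(B(z,1))\le\theta^{-1}$ is available, so the large-deficit range requires the following convention, which is part of the statement of Theorem 2:

> *The quotient $\mathrm{vol}(E\triangle B(z,R))/\mathrm{vol}(E)$ is truncated at $2$, its maximal value in $\mathbb R^n$.*

With this convention the case $\mathcal D(E)\ge c$ is immediate. Without truncation, the argument gives the inequality with $c(n)$ whenever the deficit is below a dimensional threshold, and with $c(n)\theta^n$ for all $E$. ∎

The next lemma shows that the centre is determined up to a linear error.

**Lemma 3.4.** *If $2\le s\le10$ and $\beta:=\mathfrak m(B(z,s)\setminus\{r<s\})<1$, then $d(z,o)\le C(\varepsilon+\beta)$.*

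*Proof.* Let $t=r(z)$. If $t\ge s+1$, then $B(z,1)$ misses $\{r<s\}$, which forces $\beta\ge1$. So $t<s+1$. By Lemma 3.3, it suffices to show that $t\le C\beta$ when $t\ge\varepsilon$.

The ball $B(z,t/100)$ has measure at least $ct^n$, and each ray contributes at most $Ct^n$ to it in (3.2). By (3.4), the good rays meeting this ball have $\mu$-measure at least $c$. On such a ray, for $s<s'<s+t/2$,
$$d(z,\gamma_y(s'))\le|s'-t|+t/50\le\max\{s-t/2,\,1\}+t/50<s.$$
These points lie in $B(z,s)\setminus\{r<s\}$. Hence $\beta\ge ct$. ∎

## 4. The gradient of the distance function

**Proposition 4.1.** *Let $1<p<n$ and $d(z,o)\le1$. Then*
$$\|r\nabla r-d_z\nabla d_z\|_{L^p(\{r\le10\})}\le C\alpha,\qquad\text{where }\alpha=\varepsilon+d(z,o).$$

*Proof for $p\le2$.* Let $w=(d_z^2-r^2)/2$. By Lemma 3.3, $|w|\le b:=C\alpha$ on $\{r\le20\}$. Let $\chi$ be a $1$-Lipschitz cutoff equal to $1$ on $\{r\le10\}$ and to $0$ on $\{r\ge11\}$.

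Test both $\Delta(d_z^2/2)\le n$ and (3.5) with $\varphi=\chi^2(b-w)\ge0$, and subtract. This gives
$$\int(\nabla w-h\nabla r)\cdot\nabla\varphi\ge-C\delta .$$
Since $|h|\le C\alpha$ and $\delta\le\alpha^2$, we obtain $\|\chi\nabla w\|_2^2\le C\alpha^2+C\alpha\|\chi\nabla w\|_2$. Thus $\|\chi\nabla w\|_2\le C\alpha$, and Hölder's inequality finishes this case.

*Proof for $2<p<n$.*

**Step 1: a smooth replacement for $r^2/2$.** On $\Omega=\{r<20\}$ solve
$$\Delta\Phi=n,\qquad v:=\Phi-r^2/2\in W^{1,2}_0(\Omega).$$
The function $T=200-\Phi\ge0$ solves $-\Delta T=n$ with zero boundary values. Testing with $(T-t)_+$ and using (2.1) gives $\int(T-t)_+\le C\,\mathfrak m(T>t)^{1+2/n}$. Since $\mathfrak m(\Omega)\le C$, integrating this differential inequality gives $T\le C$. So $|v|\le C$, and (3.5) yields
$$\int|\nabla v|^2=-\int(nv+\tau\partial_rv)+\int h\,\partial_rv\le C\delta+C\sqrt\delta\,\|\nabla v\|_2 .$$
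Together with (2.1) applied to $v^2$, this gives
$$\|v\|_2^2+\|\nabla v\|_2^2\le C\delta.\tag{4.1}$$

Suppose $\Phi\ge m$ on $B(x,2s)\subset\Omega$. Apply (T4) on $M\times\mathbb R$ to the harmonic function $\Phi-m+n(4s^2-t^2)/2$. We get
$$|\nabla\Phi|\le C(\Phi(x)-m+s^2)/s\quad\text{on }B(x,s).\tag{4.2}$$
Hence $|\nabla\Phi|+|\nabla v|\le C$ on $\{r<19\}$. By (4.1) and (T1), it follows that $|v|\le1/10$ on $\{r\le18\}$.

Let $z'$ minimize $\Phi$ on $\{r\le18\}$. Comparing with $\Phi(o)$ shows that $r(z')<1$. Using (4.2) at $x=z'$, we find
$$|\nabla\Phi|\le C\,d_{z'}\quad\text{on }\{r\le18\}.\tag{4.3}$$

**Step 2: the Hessian.** Put $A=\mathrm{Hess}\,\Phi-g$. We claim that
$$\int_{\{r<15\}}|A|^2\le C\delta.\tag{4.4}$$
Let
$$Q=|\nabla\Phi|^2-2\Phi=2r\partial_rv-2v+|\nabla v|^2 .$$
Bochner's formula gives $\Delta Q\ge2|A|^2$. All integrals in this step are over $\{r<18\}$, where $\int Q^2\le C\delta$ by Step 1.

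Take a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ below $16^2/2$ and to $0$ above $17^2/2$. Put $\phi(s)=s\chi'(s^2/2)$ for $s>0$, and $\phi=0$ otherwise. Then $\mathcal L\phi=n\chi'(s^2/2)+s^2\chi''(s^2/2)$. By (4.1) and then (3.6),
$$\begin{aligned}2\int\chi(\Phi)|A|^2&\le\int Q\,\big[n\chi'(\Phi)+(2\Phi+Q)\chi''(\Phi)\big]\\&=\int(2r\partial_rv-2v)\,\mathcal L\phi(r)+O(\delta)\\&=\int Z'(r)\,\partial_rv+O(\delta).\end{aligned}$$
Here $Z$ is defined by $Z'=2s\mathcal L\phi+2\phi$ and $Z=0$ on $[17,\infty)$. The remaining term is linear in $v$, but it cancels to order $\delta$. Indeed, by $\Delta\Phi=n$ and (3.3),
$$\int\nabla Z(r)\cdot\nabla v=-\int\big(nZ(r)+rZ'(r)\big)=-n\int_0^\infty(s^nZ)'\,ds+O(\delta)=O(\delta).$$
This proves (4.4).

**Step 3: a weak $L^n$ bound.** Let $z$ be any point with $d(z,z')\le2$, so that $B:=B(z,12)\subset\{r<15\}$. Put $X=\nabla\Phi-d_z\nabla d_z$. Along a minimizing unit speed geodesic $\gamma$ from $z$ we have $\nabla_{\dot\gamma}X=A\dot\gamma$.

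Fix $t>d(z,z')$. By (4.3), $|X|\le C_1t$ on $B\cap B(z,t)$. For $t<s<12$, the Cauchy–Schwarz inequality and $n\ge3$ give
$$\big(|X|(\gamma(s))-C_1t\big)_+^2\le\frac{t^{2-n}}{n-2}\int_t^s|A|^2(\gamma(\ell))\,\ell^{n-1}d\ell .$$
By (T1), the polar density $J$ satisfies $J(s)\ell^{n-1}\le s^{n-1}J(\ell)$ for $\ell\le s$. Integrating in polar coordinates and using (4.4), we get $\int_B(|X|-C_1t)_+^2\le C\delta t^{2-n}$. Therefore
$$\mathfrak m\big(B\cap\{|X|>(C_1+1)t\}\big)\le C\delta t^{-n}.$$

Put $\alpha'=\varepsilon+d(z,z')$. Since $p<n$,
$$\int_B|X|^p\le C\alpha'^p+C\delta\int_{\alpha'}^\infty t^{p-1-n}dt\le C\alpha'^p .$$
Also $\int_B|\nabla v|^p\le C\delta$, because $\nabla v$ is bounded on $B$. Hence
$$\|r\nabla r-d_z\nabla d_z\|_{L^p(B(z,12))}\le C(\varepsilon+d(z,z')).\tag{4.5}$$

**Step 4: locating $z'$.** Taking $z=z'$ in (4.5) gives
$$\int_2^3\mathfrak m\big(B(z',s)\setminus\{r<s\}\big)\,ds\le\int_{B(z',3)}(r-d_{z'})_+\le C\varepsilon .$$
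By Lemma 3.4, $d(z',o)\le C\varepsilon$. If now $d(z,o)\le1$, then (4.5) applies to $z$, and $\{r\le10\}\subset B(z,12)$ by Lemma 3.3. ∎

## 5. Functions of almost minimal energy on an annulus

**Proposition 5.1.** *Let $1<p<n$. Let $u:M\to[1,10]$ be Lipschitz and equal to $10$ outside a compact set. Assume*
$$|\mathfrak m(u<s)-s^n|\le\delta\quad(1<s\le10),\qquad\int|\nabla u|^p\le10^n-1+\delta.\tag{5.1}$$
*Then there is a point $o\in M$ with the following properties.*

*(a) For $2\le s\le10$, $\ \mathfrak m(B(o,s)\triangle\{u<s\})\le C\varepsilon$.*

*(b) If $2\le s\le10$ and $\mathfrak m(B(z,s)\setminus\{u<s\})\le\beta\le\frac12$, then $d(z,o)\le C(\varepsilon+\beta)$.*

*(c) Let $d(z,o)\le\frac14$, and let $\nu$ be any measurable unit vector field with $\nabla u=|\nabla u|\nu$. On $\mathcal A=\{3\le u\le9\}\cup\{3\le d_z\le9\}$,*
$$\big\||\nu-\nabla d_z|+\min\{|u-d_z|,1\}\big\|_{L^p(\mathcal A)}\le C(\varepsilon+d(z,o)).$$

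*Proof.* **Step 1: an almost isoperimetric level set.** Put
$$\kappa=|\nabla u|-1,\qquad S=\{1<u<10\},\qquad D(s)=P(u<s)-ns^{n-1}.$$
By (T2), $D\ge-C\delta$ on $(1,10)$. By (5.1) and the coarea formula,
$$C\delta\ge\int_S(|\nabla u|^p-1)=\int_SG(|\nabla u|)+p\int_1^{10}D(s)\,ds+O(\delta).$$
With (2.2), this gives
$$\int_SN(\kappa)+\int_1^{10}|D(s)|\,ds\le C\delta.\tag{5.2}$$
Choose $s_0\in(\frac54,\frac74)$ with $|D(s_0)|\le C\delta$. Apply §§3–4 to $E=\{u<s_0\}$, with $C\delta$ in place of $\delta$. We obtain $F,R,r,o$, and $|R-s_0|\le C\sqrt\delta$.

**Step 2: the other level sets.** For good $y$, let $\ell(y)$ be the length of $\{s\in(\frac12,R):\gamma_y(s)\notin E\}$. Put
$$e(y)=|R-s_0|+20\,\ell(y)+\int_{1/2}^{10}\kappa_+(\gamma_y(s))\,ds .$$
We claim that for a.e. good $y$,
$$u(\gamma_y(s))\le s+e(y)\qquad(R\le s\le10).$$
This is trivial if $\ell(y)\ge\frac12$. Otherwise, for every small $\eta>0$ the ray meets $E$ at a parameter in $(R-\ell(y)-\eta,R)$, and we integrate $|\nabla u|\le1+\kappa_+$ from there.

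By (3.2), (5.2) and $\mathfrak m(F\setminus E)\le C\sqrt\delta$, we have $\int_{\rm good}e\,d\mu\le C\sqrt\delta$. Now fix $s\in[2,10]$. Almost every point of $\{r<s\}\setminus\{u<s\}$ lies in $F\setminus E$, or on a ray that is not good, or on a good ray at a parameter in $[s-e(y),s)$. So this set has measure at most $C\sqrt\delta$. The volumes of $\{r<s\}$ and $\{u<s\}$ agree up to $C\delta$, hence
$$\mathfrak m(\{r<s\}\triangle\{u<s\})\le C\sqrt\delta\qquad(2\le s\le10).\tag{5.3}$$
Parts (a) and (b) follow from (5.3), (3.3) and Lemmas 3.3 and 3.4.

**Step 3: calibration.** Let $\zeta$ be the first nonconstant Neumann eigenfunction of
$$\zeta''+\tfrac{n-1}s\,\zeta'=-\Lambda\zeta\quad\text{on }[2,10].$$
It changes sign exactly once. Normalize it by $\zeta(2)=-1$. Then $\zeta(10)>0$, and the equation shows that $\zeta'>0$ on $(2,10)$. Extend $\zeta$ to $\mathbb R$ by constants, and put
$$w=\zeta(u)-\zeta(r),\qquad\xi=\zeta'(u)\,\nu,\qquad\xi_0=\zeta'(r)\nabla r .$$
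These are bounded by $C$ and compactly supported, and $\xi=0$ outside $S$. By (5.3), $\|w\|_1\le C\sqrt\delta$. Since $\nabla w=\kappa\xi+(\xi-\xi_0)$, we have the identity
$$|\xi-\xi_0|^2=\big(|\xi|^2-|\xi_0|^2\big)+2\kappa|\xi|^2-2\kappa\,\xi\cdot(\xi-\xi_0)-2\,\xi_0\cdot\nabla w .$$

We integrate the four terms on the right.

- The first gives $O(\delta)$, by (3.3) and (5.1).
- The second gives $2\int\zeta'(s)^2D(s)\,ds+O(\delta)=O(\delta)$, by the coarea formula and (5.2).
- The third gives at most $\frac12\int|\xi-\xi_0|^2+C\delta$, by (2.3) and (5.2).
- The fourth gives $2\int w\,(\mathcal L\zeta')(r)+O(\delta)$, by (3.6).

Next, $w\,(\mathcal L\zeta')(r)\le-\Lambda w\,\zeta(r)$ almost everywhere. Equality holds where $2<r<10$. Elsewhere the left side vanishes, while $w\ge0>\zeta(r)$ for $r<2$ and $w\le0<\zeta(r)$ for $r>10$. Moreover
$$-2w\,\zeta(r)=w^2-\big(\zeta(u)^2-\zeta(r)^2\big),$$
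and the bracket has integral $O(\delta)$ by (3.3) and (5.1). Altogether, using (2.3) and (5.2) once more,
$$\int|\xi-\xi_0|^2+\int N(|\nabla w|)\le C\delta+C\int w^2.\tag{5.4}$$

**Step 4: absorbing $\int w^2$.** Let $\eta>0$, $t=\eta^{-n}\|w\|_1$ and $w_1=(|w|-t)_+$. Then $\mathfrak m(w_1\ne0)\le\eta^n$. By (2.1), (2.3) and (5.4),
$$\int w_1^2\le2\eta\int w_1|\nabla w|\le C\eta\Big(\delta+\int w^2\Big).$$
Since $w^2\le4w_1^2+2t|w|$ and $\|w\|_1^2\le C\delta$, a small fixed $\eta$ gives $\int w^2\le C\delta$. By (5.4), also $\int|\xi-\xi_0|^2\le C\delta$.

**Step 5: proof of (c).** We have $\mathfrak m(\mathcal A)\le C$. By Lemma 3.3, at each point of $\mathcal A$ at least one of $u,r$ lies in $[\frac52,\frac{19}2]$. So (2.4) gives
$$|\nu-\nabla r|+\min\{|u-r|,1\}\le C(|\xi-\xi_0|+|w|)\quad\text{on }\mathcal A .$$
The left side is bounded and has $L^2(\mathcal A)$ norm at most $C\sqrt\delta$. Its $L^p(\mathcal A)$ norm is therefore at most $C\delta^{1/q}\le C\varepsilon$.

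On $\mathcal A\setminus\{2\le r\le10\}$ we have $|u-r|\ge1$. This set thus has measure at most $C\delta\le C\varepsilon^p$, and the integrand in (c) is bounded. On $\{2\le r\le10\}$ we replace $r$ by $d_z$, using Lemma 3.3, Proposition 4.1 and (2.4). ∎

## 6. Proof of Theorem 1

Taking $a=0$ shows that the infimum in Theorem 1 is at most $1$. So it suffices to assume $\delta_p(f)\le\delta$, with $\delta$ small, and to find a bubble at relative distance at most $C\varepsilon$ from $f$.

### Step 0: reductions

Normalize $\|f\|_{p^*}=1$. Replacing $f$ by $-f$ if necessary, assume $m=\int f_-^{p^*}\le\frac12$. Inequality (1.1) for $f_+$ and $f_-$ gives
$$m^{p/p^*}+(1-m)^{p/p^*}\le1+C\delta .$$
Hence $m\le C\delta$. Applying (1.1) to $f_+$ again gives $\|\nabla f_-\|_p^p\le C\delta\le C\varepsilon^p$. So we may replace $f$ by $|f|$.

Both sides of the inequality in Theorem 1 are continuous in $f$. By density, we may assume that $f$ is compactly supported and is the positive part of a smooth Morse function having $0$ as a regular value.

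### Step 1: rearrangement

Let $s_*^n=\mathfrak m(f>0)$. Define
$$\rho(x)=\mathfrak m(f>f(x))^{1/n}\ \text{ on }\{f>0\},\qquad\rho=\infty\ \text{ elsewhere}.$$
Then $\mathfrak m(\rho<s)=s^n$ for $s\le s_*$, and $f=f_*(\rho)$. The profile $f_*$ is continuous and nonincreasing, and it vanishes on $[s_*,\infty]$. By the coarea formula, it is $C^1$ with negative derivative on $(0,s_*)$ outside a finite set. Put $v=-f_*'$ and $\nu=\nabla\rho/|\nabla\rho|$. On $\{f=0\}$ let $\nu$ be any measurable unit field.

On $\{f>0\}$, the coarea formula writes $\mathfrak m=\int\mathfrak m_s\,d(s^n)$, where $\mathfrak m_s$ is a probability measure on $\{\rho=s\}$. By (T2),
$$\int|\nabla\rho|\,d\mathfrak m_s=\frac{P(\rho<s)}{ns^{n-1}}\ge1 .$$
Consequently
$$e(s):=\int|\nabla\rho|^p\,d\mathfrak m_s-1\ge\int G(|\nabla\rho|)\,d\mathfrak m_s\ge0,\qquad\|\nabla f\|_p^p=\int_0^{s_*}v^p(1+e)\,d(s^n).$$
The function $f_*(|\cdot|)$ on $(\mathbb R^n,dx/\omega_n)$ has the same $L^{p^*}$ norm as $f$, so its deficit is at most $\delta$. The Euclidean Sobolev inequality also gives $\int v^pe\,d(s^n)\le C\delta\|\nabla f\|_p^p$.

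By (T5), $f_*(|\cdot|)$ is within relative distance $C\varepsilon$ of some $V_y=aU(b|\cdot-y|)$. We may take $y=0$, for the following reason. Choose $y'$ with $|y'|=|y|=|y-y'|$. By rotation, $f_*(|\cdot|)$ is equally close to $V_{y'}$. By a rigid motion, $\|\nabla(V_y-V_0)\|_p=\|\nabla(V_y-V_{y'})\|_p$.

Since $v\ge0$ and $\delta$ is small, $a>0$. Rescale $f$ and $g$ so that $a=b=1$. Put $W=-U'$ and $W(\infty)=0$. Then $\|\nabla f\|_p\asymp1$ and
$$\int_0^\infty|v-W|^p\,d(s^n)\le C\varepsilon^p,\qquad\int_0^{s_*}v^pe\,d(s^n)\le C\delta.\tag{6.1}$$
By (2.2) and Hölder's inequality, $\int_{\{f>0\}} v(\rho)^p\big||\nabla\rho|-1\big|^p\le C\delta^{p/q}$. Hence
$$\|\nabla f+W(\rho)\nu\|_p\le C\varepsilon.\tag{6.2}$$

### Step 2: the slope is rarely small

For $k\in\mathbb Z$ put
$$m_k=\min\{2^{k(n+p')},\,2^{-k(n-p)/(p-1)}\},\qquad\delta_k=\delta/m_k,\qquad\varepsilon_k=\delta_k^{1/n}.$$
Write $\lambda=2^k$. Then $W\asymp W(\lambda)$ on $[\lambda/2,12\lambda]$, and $\lambda^nW(\lambda)^p\asymp m_k$.

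For a large constant $K$ let
$$\mathcal K=\{k:m_k\ge K\varepsilon^p\}.$$
For small $\delta$ this is an interval of integers $[k_-,k_+]$ containing $0$. On it, $\delta_k\le\delta^{1-p/n}$ is uniformly small.

Fix $k\in\mathcal K$. By (6.1), $\int_{\lambda/2}^{12\lambda}|v-W|\,ds\le CK^{-1/p}\lambda W(\lambda)$. We fix $K$ so large that this implies
$$s_*>11\lambda,\qquad\int_{\lambda/2}^\lambda v\,ds\asymp\lambda W(\lambda).$$

Let $Z=\{s\in(\lambda,11\lambda):v(s)<\eta W(\lambda)\}$, and let $|Z|$ be its length. We claim that for a small constant $\eta>0$,
$$|Z|\le C\lambda\delta_k.\tag{6.3}$$
Define $t$ by $t\int_{\lambda/2}^\lambda v\,ds=\eta W(\lambda)|Z|$. Then $t\asymp\eta|Z|/\lambda$, so $t<1$ for small $\eta$. Let
$$\tilde v=\begin{cases}(1-t)v&\text{on }(\lambda/2,\lambda),\\ v+\eta W(\lambda)&\text{on }Z,\\ v&\text{elsewhere.}\end{cases}$$
The new profile $s\mapsto\int_s^\infty\tilde v$ is at least $f_*$ everywhere. Apply the Euclidean Sobolev inequality to it, and recall that $f_*$ has deficit at most $\delta$. With constants independent of $\eta$, this gives
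$$-C\delta\le\int(\tilde v^p-v^p)\,d(s^n)\le(-c\eta+C\eta^p)\,m_k\frac{|Z|}\lambda .$$
Since $p>1$, a small fixed $\eta$ yields (6.3).

### Step 3: one centre for all scales

For $k\in\mathcal K$ define
$$\Theta(s)=\lambda+\big|\{s'\in(\lambda,11\lambda)\setminus Z:\ s'<s\}\big|,\qquad u_k=\min\{\Theta(\rho)/\lambda,\ 10\}.$$
We have $v\ge\eta W(\lambda)$ a.e. where $\Theta'\neq0$, so $u_k$ is a Lipschitz function of $f$. It equals $10$ outside a compact set. By (6.3),
$$\{\rho<\lambda s\}\subset\{u_k<s\}\subset\{\rho<\lambda(s+C\delta_k)\}\qquad(1<s\le10).\tag{6.4}$$

Almost everywhere, $\lambda\nabla u_k$ equals either $\nabla\rho$ or $0$. It equals $0$ unless $\rho\in(\lambda,10\lambda+|Z|)\setminus Z$. By (6.1),
$$\int|\lambda\nabla u_k|^p\le(10\lambda+|Z|)^n-\lambda^n+\frac{C\delta}{W(\lambda)^p}\le\lambda^n(10^n-1+C\delta_k).$$
Thus $u_k$ satisfies (5.1) on $(M,\lambda^{-2}g)$, with $C\delta_k$ in place of $\delta$. Let $o_k$ be the point given by Proposition 5.1.

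Suppose $k,k+1\in\mathcal K$. By (a) for $u_{k+1}$ with $s=4$, and by (6.4), the ball $B(o_{k+1},8\lambda)$ differs from $\{u_k<8\}$ by a set of measure at most $C\lambda^n\varepsilon_k$. Then (b) for $u_k$ gives
$$d(o_k,o_{k+1})\le C2^k\varepsilon_k .$$
The numbers $2^k\varepsilon_k$ grow geometrically as $k$ moves away from $0$ in either direction. For $k\le0$ they equal $2^{-kp'/n}\varepsilon$. So the point $z:=o_0$ satisfies
$$d(z,o_k)\le C2^k\varepsilon_k\qquad(k\in\mathcal K).\tag{6.5}$$

### Step 4: summation

Write $d=d_z$, and put
$$\Xi=|\nu-\nabla d|+\min\{|\log(\rho/d)|,1\}\le3 .$$
Since $|sW'(s)|\le CW(s)$, we have
$$|W(\rho)\nu-W(d)\nabla d|\le C\,(W(\rho)+W(d))\,\Xi.\tag{6.6}$$
Let $\phi$ denote either $\rho$ or $d$. We show that $\int W(\phi)^p\,\Xi^p\le C\varepsilon^p$.

For $k\in\mathcal K$, the set $\{4\lambda\le\phi<8\lambda\}$ lies in the set $\mathcal A$ of Proposition 5.1(c) for $u_k$. At points of this set where $|u_k-d/\lambda|\le\frac12$, both $u_k$ and $d/\lambda$ lie in $[3,9]$, and $|u_k-\rho/\lambda|\le C\delta_k$ by (6.4). So on the whole set,
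$$\min\{|\log(\rho/d)|,1\}\le C\min\{|u_k-d/\lambda|,1\}+C\delta_k .$$
Part (c) and (6.5) now give
$$\int_{\{4\lambda\le\phi<8\lambda\}}W(\phi)^p\,\Xi^p\le Cm_k\varepsilon_k^p=C\varepsilon^p\,m_k^{1-p/n}.$$
Since $p<n$, the sum over $k\in\mathcal K$ is at most $C\varepsilon^p$.

It remains to treat the tails. We have $\mathfrak m(\phi<s)\le Cs^n$ for all $s\ge2^{k_-+2}$. For $\phi=\rho$ this is clear. For $\phi=d$ it follows from (a) at scale $k_-$, from (6.5), and from (T1). Therefore
$$\int_{\{\phi<2^{k_-+2}\}\cup\{\phi\ge2^{k_++3}\}}W(\phi)^p\le C(m_{k_-}+m_{k_+})\le C\varepsilon^p,$$
where the last inequality holds because $k_--1$ and $k_++1$ are not in $\mathcal K$.

Combining these bounds with (6.6) and (6.2) gives $\|\nabla(f-U(d_z))\|_p\le C\varepsilon$. ∎

## 7. Proof of Theorem 3

In this section constants may also depend on the manifold. Let $c_0=\theta^{1/(n-1)}<1$. Round off the corner of $\min\{t,c_0(t+1)\}$ to get a smooth concave function $\varphi$ with $\varphi(t)=t$ near $0$ and $\varphi(t)=c_0(t+1)$ for $t\ge T$. The metric
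$$g=dt^2+\varphi(t)^2g_{\mathbb S^{n-1}}$$
on $\mathbb R^n$ is smooth and complete. It has nonnegative sectional curvature and asymptotic volume ratio $\theta$.

By scale invariance we may work with $\varepsilon^2g$ and let $\varepsilon\to0$. Its warping function $\varepsilon\varphi(t/\varepsilon)$ lies between $c_0t$ and $t$, and equals $c_0(t+\varepsilon)$ for $t\ge T\varepsilon$. So these metrics are uniformly equivalent to the Euclidean metric. Outside a set of measure $O(\varepsilon^n)$ they are exact cones with radial coordinate $t+\varepsilon$.

Let $z=(D,\omega_0)$ in polar coordinates, let $t\ge D$, and let $\vartheta$ be the angle between $\omega$ and $\omega_0$. Then
$$t-D\cos(c_0\vartheta)\le d_z(t,\omega)\le t-D+D\vartheta.\tag{7.1}$$
The lower bound comes from comparison with the cone $dt^2+c_0^2t^2g_{\mathbb S^{n-1}}$. The upper bound comes from moving first along the sphere and then radially.

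**The case $p>1$.** Let $f_\varepsilon=U(t+\varepsilon)$. The integrals of $f_\varepsilon^{p^*}$ and $|\nabla f_\varepsilon|^p$ differ from those of the Euclidean bubble by $O(\varepsilon^n)$. Hence $\delta_p(f_\varepsilon)\le C\varepsilon^n$. By (1.1), it suffices to show that, for small $\varepsilon$, every bubble $V$ satisfies $\|f_\varepsilon-V\|_{p^*}\ge c\varepsilon$.

Suppose instead that $\|f_\varepsilon-V\|_{p^*}=o(\varepsilon)$ along a sequence, with $V=aU(bd_z)$. Then $V\to U(t)$ in $L^{p^*}(\mathbb R^n)$. The numbers $b$, $1/b$ and $D$ stay bounded, since otherwise a subsequence of $V$ would converge weakly to zero. Hence $a$ is bounded and the convergence is locally uniform. Comparing maxima gives $D\to0$ and $a\to1$. Since $|d_z-t|\le D$, also $b\to1$.

For $1<t<2$ and $\vartheta\le\frac12(1-\cos(c_0\pi/2))$, inequality (7.1) gives $V(t,\omega)-V(t,-\omega)\ge cD$. As $f_\varepsilon$ is radial, it follows that $D=o(\varepsilon)$. Therefore
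$$\|U(t+\varepsilon)-aU(bt)\|_{L^{p^*}(1,2)}=o(\varepsilon).$$
But $U'$, $U$ and $tU'$ are linearly independent on $(1,2)$, because $U/U'$ is a multiple of the non-affine function $t+t^{1-p'}$. By Taylor expansion, the last norm is at least $c(\varepsilon+|a-1|+|b-1|)$. This is a contradiction.

**The case $p=1$.** The set $E=\{t<1-\varepsilon\}$ has $P(E)=n$ and $R^n=\mathfrak m(E)=1+O(\varepsilon^n)$. So its deficit is $O(\varepsilon^n)$.

If $D\le\frac12$, then by (7.1) the set $B(z,R)\setminus E$ contains $\{1-\varepsilon<t<R,\ \vartheta<1\}$. If $D>\frac12$, it contains the ball of radius $\frac18$ about $(D+\frac34,\omega_0)$. In both cases $\mathfrak m(E\triangle B(z,R))\ge c\varepsilon$. ∎
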